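\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Harmonic morphisms from round spheres to manifolds\\
of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\maketitle

\begin{abstract}
We determine all harmonic morphisms from a round sphere to an arbitrary
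Riemannian manifold of dimension at least three. Up to scale and
Riemannian coverings, the non-constant ones are the identity and the Hopf
fibrations. Nothing is assumed about the fibres, the critical points or
the metric of the codomain.
\end{abstract}

\section{Introduction}

A smooth map $\phi:(M^m,g)\to(N^n,h)$ is a \emph{harmonic morphism} if it
pulls back germs of harmonic functions to germs of harmonic functions. By
the work of Fuglede and Ishihara \cite{Fu,Is}, this happens exactly when
there is a function $\lambda\ge0$ on $M$, the \emph{dilation}, such that
\begin{equation}
\Delta(f\circ\phi)=\lambda^2(\Delta_hf)\circ\phi,\qquad
\nabla(f\circ\phi)\cdot\nabla(f'\circ\phi)=\lambda^2\,h(df,df')\circ\phi
\label{eq:hm}
\end{equation}
for all smooth $f,f'$. The differential vanishes where $\lambda=0$, and
elsewhere $\phi$ is a horizontally conformal submersion.

Open subsets of spheres carry many harmonic morphisms. Baird and Wood
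\cite{BW2} constructed large complex-valued families from holomorphic
data, by reduction from Euclidean space under radial projection. The same
reduction gives examples with $n\ge3$ (Example \ref{ex:local}). On the
whole sphere, the standard examples with $m>n\ge3$ are the Hopf fibrations
\begin{equation}
S^{2k+1}\to\CC P^k\ \ (k\ge2),\qquad S^{4k+3}\to\HH P^k\ \ (k\ge1),\qquad
S^{15}\to S^8.
\label{eq:hopf}
\end{equation}

The problem of finding all globally defined harmonic morphisms goes back
to the Bernstein theorem of Baird and Wood \cite{BW1} for maps from $S^3$
to a surface. Eells and Yiu \cite{EY} solved it for maps between round
spheres given by harmonic homogeneous polynomials; see \cite{Ri} for
recent work on polynomial maps. Bryant \cite{Br} solved it for an
arbitrary codomain when $m=n+1\ge4$, and his local analysis was extended
to Einstein domains by Pantilie and Wood \cite{PW}. When $\lambda$ is
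constant, the answer follows from the classification of Riemannian
submersions of spheres by Gromoll and Grove \cite{GG} and Wilking
\cite{Wi}. On Euclidean space, Ababou, Baird and Brossard \cite{ABB}
proved that harmonic morphisms $\RR^m\to\RR^n$ are polynomial for $n\ge3$;
many of these have critical points.

Here we solve the problem for all $m$ and every codomain of dimension
$n\ge3$ (Theorem \ref{th:main}):

\medskip
\noindent\emph{After a constant rescaling of $h$, every non-constant
harmonic morphism $\phi:S^m\to(N^n,h)$ with $n\ge3$ is a Riemannian
covering, or a Hopf fibration followed by a Riemannian covering.}
\medskip

\noindent Since $N$ is unknown, we work with the foliation by fibres,
which we continue to the complex sphere. We show in turn that:

(i) the horizontal distribution is algebraic (Section \ref{sec:alg});

(ii) it is rational, and $\lambda^{2(n-2)}$ is a polynomial (Sections
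\ref{sec:cont} and \ref{sec:inf});

(iii) $\lambda$ is locally constant along the fibres (Section
\ref{sec:lines});

(iv) $\phi$ has no critical points (Section \ref{sec:crit}).

\noindent The theorem of Gromoll, Grove and Wilking then applies. The
argument needs $n\ge3$, and maps to surfaces are not treated.

Step (i) uses the counting argument of Siegel and Andreotti \cite{An},
with a bound on vanishing orders of the kind found in \cite{DF}. For
singular Riemannian foliations, algebraicity was proved by Lytchak and
Radeschi \cite{LR}; their averaging argument needs the Laplacian to
preserve basic functions, which we only know after step (iii). Lemma
\ref{lem:ext} is modelled on Zerner's theorem on non-characteristic
boundaries \cite{Ze}, and the series in Section \ref{sec:inf} are the
usual expansions at conformal infinity (cf.\ \cite{GZ}).

\section{Complexification and basic functions}\label{sec:prelim}

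Until Theorem \ref{th:main}, $\phi:S^m\to(N^n,h)$ is a non-constant
harmonic morphism from the unit sphere to a connected smooth Riemannian
manifold, with $m>n\ge3$. We use the following facts \cite{Fu,BW3}. A
non-constant harmonic morphism is open, and its regular points are dense.
At each point it has a first non-constant Taylor term, the \emph{symbol},
which is a homogeneous polynomial harmonic morphism between the tangent
spaces. In particular $\phi$ is onto and $N$ is compact.

\begin{lemma}\label{lem:an}
Harmonic coordinates give $N$ a real-analytic structure in which $\phi$
and $h$ are analytic. The map $\phi$ has finitely many critical values.
\end{lemma}

\begin{proof}
In harmonic coordinates $y$ about $\phi(x)$, the components $\phi^a$ are
harmonic, hence analytic. We use the theorem of Eakin and Harris
\cite{EH}: if an analytic germ $\phi:(\RR^m,0)\to(\RR^n,0)$ has generic
rank $n$, then a formal series $\hat F$ converges whenever
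$\hat F\circ\phi$ does. As $\phi$ is open, it follows that a smooth
function $F$ is analytic in $y$ near $\phi(x)$ whenever $F\circ\phi$ is
analytic near $x$.

This applies to all harmonic functions, so the transition maps are
analytic. It also applies to $h^{ab}/h^{11}$, whose pull-back is by
(\ref{eq:hm}) a smooth quotient of analytic functions, and so analytic.
Since $n\ne2$, the equations $\partial_a(\sqrt{\det h}\,h^{ab})=0$ then
show that $d\log h^{11}$ is analytic. Finally, the compact analytic set
$\{d\phi=0\}$ has finitely many components, and $\phi$ is constant on
each.
\end{proof}

Let $X=\{z\in\CC^{m+1}:z\cdot z=1\}$, with its complex-bilinear metric.
Write $Q$ for its projective closure and $Q_\infty=Q\setminus X$. The
symbol $|z|$ denotes the Hermitian norm. Near a regular point of $\phi$,
the vertical distribution $\Vv=\ker d\phi$, the horizontal distribution
$\Hh=\Vv^\perp$, the orthogonal projection $\Pi$ onto $\Hh$, and $\lambda$
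all extend holomorphically to an open set of $X$. If $\kappa$ is the mean
curvature vector of the fibres, then
\begin{equation}
(\mathcal L_Vg)|_{\Hh}=-2V(\log\lambda)\,g|_{\Hh}\quad(V\in\Vv),\qquad
(n-2)\,\Pi\nabla\log\lambda=-(m-n)\kappa .
\label{eq:fol}
\end{equation}
These equations say precisely that the local leaf space of $\Vv$ has a
metric $h$ satisfying (\ref{eq:hm}) \cite[\S1.2]{Br}. They persist under
analytic continuation. So every continuation of $(\Pi,\lambda)$ with
$\lambda\ne0$ has such a holomorphic metric $h$ on its local leaf spaces.

Let $\Omega$ be the pull-back of the volume form of $h$, defined up to
sign, and put
\begin{equation}
\Theta=\lambda^{2(n-2)},\qquad T=\Theta\,\Pi,\qquad
\Xi=\Omega^{\otimes2(n-2)}.
\label{eq:tensors}
\end{equation}
These three tensors are real-analytic on all of $S^m$, since
$n\lambda^2=\|d\phi\|^2$ and $\lambda^2\Pi$ corresponds to $\phi^*h$.

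A local function is \emph{basic} if it is killed by $\Vv$. Let
$y^1,\dots,y^n$ be independent basic functions, and let
$\sigma=\nabla y^1\cdot\nabla y^1$ be non-zero. Then
\[
b=\lambda^2/\sigma,\qquad g^{ab}=\sigma^{-1}\nabla y^a\cdot\nabla y^b,
\qquad \mu=b^{n/2-1}\det(g^{ab})^{-1/2}
\]
are basic. From $h^{ab}=g^{ab}/b$ we get, for basic $f$,
\begin{gather}
\sigma^{-1}\Delta f=\mu^{-1}\partial_a(\mu g^{ab}\partial_bf),
\label{eq:div}\\
\Theta=\sigma^{n-2}\mu^2\det(g^{ab}),\quad
\Pi=\sigma^{-1}g_{ab}\nabla y^a\otimes dy^b,\quad
\Omega=\pm b\mu\,dy^1\wedge\dots\wedge dy^n,
\label{eq:gauge}
\end{gather}
where $\partial_a=\partial/\partial y^a$ and $(g_{ab})$ is the inverse of
$(g^{ab})$.

Finally, let $\Cc$ be the set of pairs $(z,v)$ where $z\in X$ lies near a
fixed regular point and $v\in\Hh_z$ is a non-zero null vector. It is a
complex manifold of dimension $m+n-1$.

\section{Algebraicity of the horizontal distribution}\label{sec:alg}

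The Lie algebra $\mathfrak{so}(m+1,\CC)$ acts by vector fields which
commute with $\Delta$. So each element $P$ of its enveloping algebra gives
an operator $Df=P(f\circ\phi)$ from local harmonic functions on $N$ to
local harmonic functions on $S^m$. Let $\mathcal D_j$ be the space of
operators obtained from elements of order at most $j$. Below, $j\ge1$, and
$C$ denotes constants independent of $j$ and $D$.

\begin{lemma}\label{lem:count}
$\dim\mathcal D_j\le Cj^{m+n-2}$.
\end{lemma}

\begin{proof}
There is a $\delta>0$ with the following property. If $f$ is harmonic on
$B(y,\delta/2)\subset N$ and $|f|\le1$, then some harmonic function on
$B(y,\delta)$, bounded by $C^j$, has the same $j$-jet at $y$. To see this,
take the Cauchy data of $f$ on a coordinate hyperplane through $y$ and
replace them by their Taylor polynomials of degree $j$. These are bounded
by $C^j$ on a fixed polydisc. Now apply the linear Cauchy--Kovalevskaya
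theorem, whose radius of existence is independent of $f$ and $j$ and
uniform in $y$.

For $D\in\mathcal D_j$, let $|D|(x)$ be the supremum of $|Df(x)|$ over
harmonic $f$ on $B(\phi(x),\delta)$ with $|f|\le1$. Since $Df(x)$ depends
only on a $j$-jet,
\begin{equation}
|Df(x)|\le C^j\,|D|(x)\sup_{B(\phi(x),\delta/2)}|f|.
\label{eq:norm}
\end{equation}
Harmonic functions extend holomorphically with uniform bounds. Hence there
is a $K>2$ such that, for small $\eps$ and some $\theta\in(0,1)$, every
harmonic $u$ on $B(x,K\eps)\subset S^m$ satisfies
\begin{equation}
\sup_{B(x,2\eps)}|u|\le C\sup_{B(x,\eps)}|u|^{\theta}
\sup_{B(x,K\eps)}|u|^{1-\theta},\qquad
\sup_{B(x,\eps)}|u|\le C2^{-l}\sup_{B(x,K\eps)}|u|,
\label{eq:balls}
\end{equation}
where $l$ is the vanishing order of $u$ at $x$. Fix $\eps$ so that every
$\phi(B(x,K\eps))$ has diameter less than $\delta/2$.

Let $D\ne0$, normalized by $\sup|D|=1$, and put
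$M(x)=\sup_{B(x,\eps)}|D|$. Applying (\ref{eq:norm}) and the first
inequality of (\ref{eq:balls}) to $u=Df$ gives $M(x')\le C^jM(x)^\theta$
whenever $\dist(x,x')\le\eps$. A fixed point $x_0$ can be joined to any
other in a bounded number of such steps, so $M(x_0)\ge C^{-j}$. Thus there
is a harmonic $f$ with
\[
\sup_{B(x_0,\eps)}|Df|\ge C^{-j},\qquad \sup_{B(x_0,K\eps)}|Df|\le C^j .
\]
By the second inequality, $Df$ vanishes at $x_0$ to order at most $l=Cj$.

So $\mathcal D_j$ injects into the space of linear maps from $(l+j)$-jets
of harmonic functions at $\phi(x_0)$ to $l$-jets of harmonic functions at
$x_0$. These jet spaces have dimensions $O(j^{n-1})$ and $O(j^{m-1})$.
\end{proof}

\begin{proposition}\label{pr:alg}
The components of $\Pi$ and of $d\log\lambda$ are algebraic functions.
\end{proposition}

\begin{proof}
Let $\mathcal M\subset\Lambda^2\CC^{m+1}$ be the Zariski closure of the
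cone $\{z\wedge v:(z,v)\in\Cc\}$. If $P$ has order $j$, its principal
symbol $p$ is a homogeneous polynomial on $\Lambda^2\CC^{m+1}$. Let $x$ be
a real regular point and $w$ a complex null covector at $\phi(x)$. By the
Cauchy--Kovalevskaya theorem there is a harmonic germ $f$ whose first
Taylor term is $w^j$. For it,
\[
P(f\circ\phi)(x)=j!\,p(x\wedge v),\qquad v=(\phi^*w)^\sharp .
\]
So if $P$ gives the zero operator, then $p$ vanishes on $\mathcal M$.
Hence $\dim\mathcal D_j\ge\sum_{i\le j}\dim\CC[\mathcal M]_i$, and Lemma
\ref{lem:count} gives $\dim\mathcal M\le m+n-2$.

For a non-zero null vector $v\in T_zX$, the bivector $z\wedge v$
determines $v$ up to sign, and then $z$ modulo $v$. Therefore $\Cc$ lies
in an algebraic set of its own dimension $m+n-1$. Since $\Hh$ is spanned
by its null vectors, $\Pi$ is algebraic. By (\ref{eq:fol}), so is
$d\log\lambda$.
\end{proof}

\section{Continuation to the complex sphere}\label{sec:cont}

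By Proposition \ref{pr:alg} there is an algebraic hypersurface
$\Gamma\subset X$ such that $\Pi$ and $\log\lambda$ continue along every
path in $X\setminus\Gamma$, and $\Pi$ has finitely many branches. The
components of $\Gamma$ are of two kinds.

\begin{definition}
A hypersurface of $X$ is \emph{null} if its normal vector is null at every
smooth point.
\end{definition}

\begin{lemma}\label{lem:ext}
Let $\Sigma\subset X$ be a null algebraic hypersurface.

{\rm(a)} Every component of $\Sigma$ meets $S^m$.

{\rm(b)} If $u$ is holomorphic near $S^m$ and continues along every path
in $X\setminus\Sigma$, then $u$ extends holomorphically to $X$.
\end{lemma}

\begin{proof}
On $X$ we have $|z|^2\ge1$, with equality exactly on $S^m$. For $R>1$ let
$X_R=\{|z|^2<R\}$, and let $p\in\partial X_R$. The complex tangent
hyperplane of $\partial X_R$ at $p$ has normal $\bar p-Rp$. The square of
this vector is $1-R^2$, so it is not null. Choose holomorphic coordinates
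$\zeta$ centred at $p$ with
$|z|^2-R=\operatorname{Re}\zeta_1+O(|\zeta|^2)$.

Suppose that $p\in\Sigma$. A hyperplane contained in the tangent cone of
$\Sigma$ at $p$ is a limit of tangent hyperplanes of $\Sigma$. Indeed, near
a generic point of the corresponding divisor of the normalized blow-up,
$\Sigma$ is parametrized as $t^k(e(\xi)+O(t))$, where $e$ and its
derivatives span the hyperplane. Such a limit has null normal, so it is
not $\{\zeta_1=0\}$. We may therefore assume that the $\zeta_2$-axis is
not in the tangent cone.

Put $\hat\zeta=(\zeta_1,\zeta_3,\dots,\zeta_m)$. Then $\Sigma$ is given by
a Weierstrass polynomial in $\zeta_2$ whose roots satisfy
$|\zeta_2|\le C|\hat\zeta|$. For small $\delta>0$ and $\hat\zeta$ near
$(-\delta,0,\dots,0)$, the disc $\{|\zeta_2|<3C\delta\}$ over $\hat\zeta$
contains all the roots and lies in $X_R$. In particular $\Sigma$ meets
$X_R$. Applying this at a minimum of $|z|^2$ on a component proves (a).

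For (b), suppose that $u$ extends to $X_R$. It suffices to extend it
across each $p\in\partial X_R$, and only $p\in\Sigma$ needs an argument.
Let $U=\{|\hat\zeta|<\eps,\ |\zeta_2|<2C\eps\}$ and take $\delta\ll\eps$.
Off the discriminant, $U\setminus\Sigma$ is a bundle of punctured discs,
with a constant section which is contractible in $U\setminus\Sigma$. Hence
$\pi_1(U\setminus\Sigma)$ is generated by loops in a generic one of the
discs above. These loops lie in $X_R$, so $u$ continues to a single-valued
function on $U\setminus\Sigma$. Its Cauchy integral over
$|\zeta_2|=3C\eps/2$ is holomorphic near $p$, and agrees with $u$ on those
discs. This is the required extension.
\end{proof}

We say that $\Hh$ is \emph{isotropic along} a hypersurface $D$ if its
limit at generic points of $D$ consists of null vectors.

\begin{lemma}\label{lem:nonnull}
Let $D$ be a component of $\Gamma$ which is not null. Then each branch of
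$(\Theta,T,\Xi)$ is holomorphic at generic points of $D$. If $\Theta=0$ on
$D$, then either $\Xi=0$ on $D$ or $\Hh$ is isotropic along $D$.
\end{lemma}

\begin{proof}
Take Gaussian coordinates $(z_1,z')$ along $D$, so that the metric is
$dz_1^2+g_{z_1}$. On a cover $z_1=u^k$ the given branch of $\Vv$ is
meromorphic. At a generic point of $\{u=0\}$ it therefore defines a regular
foliation of the cover, with holomorphic first integrals $y^1,\dots,y^n$.
For holomorphic $f(z')$ we have
\begin{equation}
k^2z_1^2\Delta(u^jf)=j(j-k)u^jf+O(u^{j+k}),\qquad z_1^2\Delta f=O(u^{2k}).
\label{eq:indicial}
\end{equation}
It follows that \emph{a formal harmonic series $\sum_{j\ge0}u^jf_j(z')$ is
a series in $z_1$}: the terms with $k\nmid j$ also form a harmonic series,
which cannot have a lowest term.

Suppose first that the foliation is transverse to $\{u=0\}$. The
$h^{ab}$ are functions of $y$ alone, so they are holomorphic and
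non-degenerate across $u=0$. We may thus choose the $y^a$ to be harmonic,
and they are then holomorphic in $z$. Hence so are
$\lambda^2\Pi=h_{ab}\nabla y^a\otimes dy^b$, its trace, and $\Omega$. If
$\lambda=0$ and $\Omega\ne0$ on $D$, then the $\nabla y^a$ are independent
there and have zero inner products, so $\Hh$ is isotropic along $D$.

Suppose next that the foliation is tangent to $\{u=0\}$, and take $y^1$ to
be $u$ times a unit. The operator
\[
L=(\nabla\log y^1\cdot\nabla\log y^1)^{-1}\Delta=(1+O(u))\,k^2z_1^2\Delta
\]
preserves basic functions. By (\ref{eq:indicial}) we can solve $Lf=0$ in
formal basic series, order by order in $y^1$, except possibly at order
$k$. No obstruction arises there. For if $Lf=O(u^k)$, then
(\ref{eq:indicial}) gives first $f-f|_{u=0}=O(u^k)$ and then
$Lf=O(u^{k+1})$. So there are formal basic harmonic series
\[
f^1=(y^1)^k+O(u^{k+1}),\qquad f^a=y^a+O(u)\quad(a\ge2).
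\]
They are series in $z_1$, and their differentials are independent along
$D$. Since $\Vv$ is the common kernel of these differentials, it is
holomorphic in $z$ and tangent to $D$. Thus we may take $k=1$.

Now $\sigma=\nabla y^1\cdot\nabla y^1$ is a unit, and the $g^{ab}$ are
holomorphic. By (\ref{eq:div}) with $f=y^1$, the function
$g^{a1}\partial_a\log\mu$ is holomorphic. As $g^{11}=1$, integration along
the field $g^{a1}\partial_a$ shows that $\log\mu$ is holomorphic. By
(\ref{eq:gauge}), $\Theta$ and $T$ are holomorphic, and $\Xi$ is
$\Theta^2$ times a holomorphic tensor.
\end{proof}

\begin{proposition}\label{pr:entire}
The tensors $\Theta$, $T$, $\Xi$ are holomorphic on $X$, and $\Pi$ is
rational. On each component $D$ of $\{\Theta=0\}$, either $\Xi=0$ or $\Hh$
is isotropic along $D$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the union of the null components of $\Gamma$. By Lemma
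\ref{lem:nonnull} and Hartogs' theorem, the components of the three
tensors in $\CC^{m+1}$ continue along every path in $X\setminus\Sigma$. By
Lemma \ref{lem:ext}(b) they extend to $X$. So $\Pi=T/\Theta$ is
single-valued and algebraic, hence rational.

A component $D$ of $\{\Theta=0\}$ lies in $\Gamma$. If it is not null,
Lemma \ref{lem:nonnull} applies. If it is null, it has a real point, near
which $\phi$ itself extends holomorphically. At points of $D$ near this
one where $\Xi\ne0$, the $\nabla\phi^a$ are independent and have zero
inner products.
\end{proof}

\section{Behaviour at infinity}\label{sec:inf}

We now rule out the case in which $\Xi$ does not vanish. After a complex
rotation, any point of $Q_\infty$ has coordinates
$(\rho,x)\in\CC\times\CC^{m-1}$ on $Q$ given by
\[
z^1+\ii z^2=1/\rho,\qquad z^1-\ii z^2=(\rho^2+x\cdot x)/\rho,\qquad
(z^3,\dots,z^{m+1})=\ii x/\rho .
\]
Then $Q_\infty=\{\rho=0\}$ and, with $\vartheta=\rho\,\partial_\rho$,
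\begin{equation}
g=-\rho^{-2}(d\rho^2+dx\cdot dx),\qquad
-\Delta=\vartheta(\vartheta-m+1)+\rho^2\Delta_x .
\label{eq:inf}
\end{equation}
Being rational, $\Vv$ is a regular foliation of $Q$ near a generic point
of $Q_\infty$.

\begin{lemma}\label{lem:poly}
The foliation $\Vv$ is tangent to $Q_\infty$, and $\Theta$ is a
polynomial.
\end{lemma}

\begin{proof}
If $\Vv$ were transverse, $h$ would be holomorphic and non-degenerate at
generic points of $Q_\infty$, as before. Then
$n\lambda^2=h_{ab}\nabla y^a\cdot\nabla y^b=O(\rho^2)$, so $\Theta$ would
be a holomorphic function on $Q$ vanishing on $Q_\infty$. This is
impossible.

So at a generic point of $Q_\infty$ there are holomorphic first integrals
$r,y^2,\dots,y^n$ with $r/\rho$ a unit. We use (\ref{eq:div}) and
(\ref{eq:gauge}) with $y^1=\log r$. By (\ref{eq:inf}), the function
$\sigma$ and the vector field $Y=\nabla r/(\nabla r\cdot\nabla r)$ are
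holomorphic, and
\begin{equation}
\sigma=-1+O(r),\qquad Yr=1,\qquad g^{a1}\partial_a=rY .
\label{eq:Y}
\end{equation}
Also $\sigma^{-1}\Delta\log r=1-m+O(r)$. Hence (\ref{eq:div}) gives
$rY(\log\mu)=1-m+O(r)$ with a holomorphic remainder, so that
\begin{equation}
\mu=r^{1-m}\times\text{(a unit)}.
\label{eq:mu}
\end{equation}
By (\ref{eq:gauge}), $\Theta$ is meromorphic at generic points of
$Q_\infty$. It is therefore meromorphic on $Q$, and so a polynomial.
\end{proof}

In the same notation, $L=\sigma^{-1}\Delta$ preserves holomorphic basic
functions, and
\begin{equation}
L(r^jf)=j(j-m+1)\,r^jf+O(r^{j+1})
\label{eq:roots}
\end{equation}
for every holomorphic $f$. The next proof uses both of the roots $j=0$ and
$j=m-1$.

\begin{proposition}\label{pr:vanish}
The tensor $\Xi$ vanishes wherever $\Theta$ does.
\end{proposition}

\begin{proof}
We may suppose that $\Theta$ has a pole of order $\delta>0$ along
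$Q_\infty$. Write $\Theta_\infty=(\rho^\delta\Theta)|_{\rho=0}$. Let $D$ be
a component of $\{\Theta=0\}$, and let $Z$ be a component of
$\overline D\cap Q_\infty$. Then $Z$ is a hypersurface of $Q_\infty$ on
which $\Theta_\infty$ vanishes.

The foliation $\Vv$ may be singular along $Z$. However, it induces a
rational foliation $\Vv_\infty$ of $Q_\infty$, and this is regular at a
generic point $p$ of $Z$. Let $\eta^2,\dots,\eta^n$ be independent first
integrals of $\Vv_\infty$ near $p$. Let $p'$ be a generic point of
$Q_\infty$ close to $p$, where we use the notation of Lemma
\ref{lem:poly}, and put $\alpha=(r/\rho)|_{\rho=0}$. Since
$\Theta/\sigma^{n-2}$ is basic,
\begin{equation}
\alpha^\delta\,\Theta_\infty\ \text{ is a first integral of }\Vv_\infty .
\label{eq:alpha}
\end{equation}

\emph{Step 1: there is a first integral $J\not\equiv0$ of $\Vv_\infty$,
holomorphic near $p$, which vanishes on $Z$.}
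Let $f(x)$ be holomorphic near $p$. By (\ref{eq:inf}) it has a holomorphic
extension $Ef$ to a neighbourhood of $p$ in $Q$, unique modulo
$\rho^{m-1}$, with $\Delta Ef=O(\rho^{m-1})$. If $f$ is a first integral of
$\Vv_\infty$, then by (\ref{eq:roots}) the same recursion can be carried
out near $p'$ in basic functions. So $Ef$ is basic modulo $\rho^{m-1}$
there.

Suppose that $E(\eta^a\eta^b)\equiv E\eta^a\,E\eta^b$ modulo $\rho^{m-1}$
for all $a,b\ge2$. Near $p'$ choose basic functions $y^a\equiv E\eta^a$.
Then $\Delta y^a$ and $\Delta(y^ay^b)$ are $O(r^{m-1})$, and hence
$g^{ab}=O(r^{m-1})$ for $a,b\ge2$. By (\ref{eq:div}) and (\ref{eq:mu}),
\[
r\partial_r(\mu g^{1a})=\mu Ly^a-\sum_{b\ge2}\partial_b(\mu g^{ba})=O(1).
\]
So the meromorphic function $\mu g^{1a}$ has no pole, that is,
$g^{1a}=O(r^{m-1})$. Thus $n-1$ rows of $(g^{ab})$ are $O(r^{m-1})$, and
(\ref{eq:gauge}) gives $\Theta=O(r^{(m-1)(n-3)})$. As $n\ge3$, this
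contradicts $\delta>0$.

Therefore, for some $a,b$ and some $i$ with $0<i<m-1$,
\[
E(\eta^a\eta^b)-E\eta^a\,E\eta^b=\rho^ie(x)+O(\rho^{i+1}),
\]
where $e\not\equiv0$ is holomorphic near $p$. The left side is basic
modulo $\rho^{m-1}$ near $p'$, so $e/\alpha^i$ is a first integral. By
(\ref{eq:alpha}), $J=e^\delta\Theta_\infty^i$ is a first integral near
$p'$, hence near $p$. It vanishes on $Z$.

\emph{Step 2: $\Hh$ is not isotropic along $D$.}
Let $\Theta_\infty$ and $J$ vanish on $Z$ to orders $k$ and $k'$. After
moving $p$ slightly along $Z$, the function $J^k\Theta_\infty^{-k'}$ is a
unit at $p$. Let $A$ be a branch of its power with exponent
$(m-1)/(k'\delta)$. By (\ref{eq:alpha}), $A/\alpha^{m-1}$ is a first
integral. Put
\[
u=\rho^{m-1}\sum_{l\ge0}
\frac{(-\rho^2)^l\,\Delta_x^lA}{\prod_{q=1}^l2q(2q+m-1)} .
\]
The denominator is at least $(2l)!$, so the series converges near $p$ by
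Cauchy's estimates. By (\ref{eq:inf}), $\Delta u=0$.

Near $p'$, (\ref{eq:roots}) gives a formal basic harmonic series with the
same leading term as $u$. It also shows that a harmonic series with this
leading term is unique. So $u$ is basic near $p'$, and by continuation
$\nabla u$ is horizontal near $p$. But near $p$ in $X$, the field
$\nabla\log u$ is holomorphic and
\[
\nabla\log u\cdot\nabla\log u=-(m-1)^2+O(\rho)\ne0 .
\]
Since $D$ has generic points arbitrarily near $p$, $\Hh$ is not isotropic
along $D$. By Proposition \ref{pr:entire}, $\Xi=0$ on $D$.
\end{proof}

\section{Horizontal null lines}\label{sec:lines}

For $c=(z,v)\in\Cc$ put $\psi(c)=(y,w)$, where $y=\phi(z)$ and
$w=\lambda^{-2}d\phi(v)$. Then $\psi$ is a submersion to the space of null
vectors of the complexified codomain, and $\lambda^{-2}v$ is the horizontal
lift of $w$. For small $t$,
\begin{equation}
\phi(z+tv)=\exp_y(sw),\qquad
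s=s(c,t)=\int_0^t\lambda^2(z+t'v)\,dt' .
\label{eq:line}
\end{equation}
Indeed, choose a local function $f$ with null gradient and
$\nabla f(y)=w$. Then $f\circ\phi$ has null gradient, equal to $v$ at $z$.
Integral curves of null gradients are null geodesics, which in $X$ are
straight lines, and $d\phi(\nabla(f\circ\phi))=\lambda^2\nabla f$.

\begin{lemma}\label{lem:lines}
If $W$ is the horizontal lift of a vector field on a local leaf space,
then $W(\log\lambda)$ is basic.
\end{lemma}

\begin{proof}
Define $\ev:\Cc\times\CC\to X$ by $\ev(z,v,t)=z+tv$. By (\ref{eq:line}),
$\ev^*\Omega$ is, for small $t$, the pull-back of a form under $(\psi,s)$.
So it is closed, and is annihilated by the vectors in $\ker d(\psi,s)$.
Both properties persist when $\ev^*\Omega$ and $s$ are continued in the
complement of the zeros of $\Theta\circ\ev$. The form is not identically
zero.

We work near a generic $c$. There the polynomial $t\mapsto\Theta(z+tv)$ has
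constant degree, and its roots are holomorphic in $c$ with constant
multiplicities. Near a root $t_0(c)$, any branch has the form
\begin{equation}
\lambda^2=(t-t_0)^\gamma\times\text{(a unit)},\qquad
s=s_0(c)+(t-t_0)\,\lambda^2\,k(c,t),
\label{eq:root}
\end{equation}
with $\gamma>0$ and with $s_0$, $k$ holomorphic.

We claim that $ds_0$ vanishes on $\ker d\psi$. On the cover
$t=t_0(c)+u^{2(n-2)}$, both $s$ and $\ev^*\Omega$ are holomorphic. By
Proposition \ref{pr:vanish}, $\ev^*\Omega$ is zero at the points of
$\{u=0\}$. If the claim failed, the restriction of $(\psi,s)$ to $\{u=0\}$
would be a submersion at some point. Near that point $\ev^*\Omega$ would be
the pull-back under $(\psi,s)$ of a form vanishing on an open set. This
contradiction proves the claim.

Now take $\xi\in\ker d\psi_c$, and put $\chi(t)=\lambda^{-2}\xi(s)$ and
$\Lambda=\log\lambda^2\circ\ev$. By the claim and (\ref{eq:root}), every
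branch of $\chi$ is holomorphic at every root. So $\chi$ is entire. Since
$\partial_ts=\lambda^2$,
\[
\chi'+(\partial_t\Lambda)\chi=\xi(\Lambda),\qquad \chi(0)=0 .
\]
As $t\to\infty$, $\xi(\Lambda)$ is bounded and
$\partial_t\Lambda=\gamma_\infty/t+O(t^{-2})$ with $\gamma_\infty\ge0$.
Integrating along rays gives $\chi=O(|t|)$, so $\chi$ is linear. Hence, at
$t=0$,
\[
0=\chi''=\xi(\partial_t\Lambda)-(\partial_t\Lambda)\,\xi(\Lambda)
=\lambda^2\,\xi\bigl(\lambda^{-2}v(\log\lambda^2)\bigr).
\]
Thus the derivative of $\log\lambda$ along the horizontal lift of any null
vector is locally constant on the fibre. Null vectors span, and the
resulting identity holds everywhere by analytic continuation.
\end{proof}

\begin{proposition}\label{pr:basic}
The dilation $\lambda$ is basic.
\end{proposition}

\begin{proof}
We work at a generic point of $Q_\infty$, with $\sigma$ and $Y$ as in
(\ref{eq:Y}). The field $Y$ is a horizontal lift and $\lambda^2/\sigma$ is
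basic, so $Y(\log\sigma)$ is basic by Lemma \ref{lem:lines}. Now $Y$ is
holomorphic and transverse to $Q_\infty$, its flow permutes the leaves, and
$\sigma=-1$ on $Q_\infty$. Integrating along $Y$ shows that $\sigma$ is
basic. Hence so is $\lambda$.
\end{proof}

Proposition \ref{pr:basic} fails on proper open subsets of the sphere:

\begin{example}\label{ex:local}
Quaternion multiplication $\HH^2\to\HH$ followed by radial projection is a
harmonic morphism which is constant along rays. It reduces to the harmonic
morphism $(a,b)\mapsto ab/|ab|$ from $S^7\setminus\{ab=0\}$ onto $S^3$. The
dilation $1/(|a||b|)$ is not constant on the fibres. Here $\Theta$ has
poles on two null hypersurfaces, whose real points are the points removed.
\end{example}

\section{Critical points and the classification}\label{sec:crit}

We return to the real sphere. We write $f\asymp f'$ if $f/f'$ lies between
two positive constants.

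\begin{proposition}\label{pr:crit}
The map $\phi$ has no critical points.
\end{proposition}

\begin{proof}
Suppose that $x_0$ is critical. Take normal coordinates $y$ on a ball $B$
centred at $\phi(x_0)$ which contains no other critical value. Let $U$ be
the component of $\phi^{-1}(B)$ containing $x_0$, and let
$F=U\cap\phi^{-1}(0)$. This is a compact analytic set. It contains no
hypersurface, for $d\phi$ would vanish there, and harmonic coordinates
would pull back to functions with zero Cauchy data. So $U\setminus F$ is
connected.

The proper submersion $U\setminus F\to B\setminus\{0\}$ has simply
connected base, and hence connected fibres. By Proposition
\ref{pr:basic}, $\lambda=\ell\circ\phi$ for a positive function $\ell$ on
$B\setminus\{0\}$. So $\phi$ is a Riemannian submersion there for the metric
$h_0=\ell^{-2}h$.

\emph{Step 1: $F$ is a submanifold.}
Let $x\in F$, and let $\Phi$ be the symbol at $x$, of degree $d$. It is the
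limit of $\eps^{-d}\phi(\exp_x\eps\xi)$ as $\eps\to0$. Being open and
homogeneous, $\Phi$ is onto. By Euler's identity its non-zero values are
regular. The implicit function theorem and compactness of the unit sphere
now give $\ell(y)\asymp|y|^{1-1/d}$. So $d$ is independent of $x$, and
$d\ge2$.

Let $t=\dist(\cdot,F)$. Projecting and lifting curves shows that, near
$F$, $t$ is the $h_0$-distance from $\phi$ to $0$. Thus $t$ is basic and
$|\phi|\asymp t^d$. It follows that the rescalings of $F$ about $x$
converge to $F_0=\Phi^{-1}(0)$, and that
$|\Phi|\asymp\dist(\cdot,F_0)^d$. So the polynomial $\Phi$ of degree $d$
vanishes to order $d$ at every point of $F_0$. Hence
$F_0=\{\xi:\partial_\xi\Phi\equiv0\}$, a linear subspace.

The derivatives of $\phi$ of order $d-1$ vanish on $F$, and their
differentials at $x$ have common kernel $F_0$. So $F$ lies locally in an
analytic submanifold with tangent space $F_0$. It is not a proper analytic
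subset of that submanifold, since its rescalings converge to all of $F_0$.
Hence $F$ is a submanifold. We work near its component through $x_0$, whose
codimension we call $c$.

\emph{Step 2: the leading terms.}
Regard $\Phi$ as a map on the normal space $\RR^c$ at $x$. It is a
submersion with connected fibres off the origin. Since $\nabla t$ is
horizontal, the radial field $\xi$ is horizontal for $\Phi$. By Euler's
identity $\nabla|\Phi|^2$ is then radial, so $|\Phi|=a|\xi|^d$. The
constant $a$ is independent of $x$, because
$\ell(y)\sim d\,a^{1/d}|y|^{1-1/d}$. As $|\Phi|^{2-n}$ is harmonic,
\begin{equation}
c-2=d(n-2),\qquad\text{and in particular } c\ge4 .
\label{eq:codim}
\end{equation}

Use polar coordinates $(t,\xi)$ about $F$, with $\xi$ a unit normal vector
and $S_\xi$ its shape operator. Put $R=|\phi|$. Then $R/t^d$ is smooth and
positive up to $t=0$, and we have expansions
\begin{gather*}
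\log R=\log a+d\log t+tq_1+t^2q_2+O(t^3),\\
\Delta t=\frac{c-1}{t}-\tr S_\xi-\beta t+O(t^2),\qquad
\beta=\frac{c-1}{3}+m-c+\tr S_\xi^2>0,
\end{gather*}
where $q_1,q_2$ are functions of $\xi$.

Suppose that a basic function has a leading term $t^jq(\xi)$ which is
harmonic on $\RR^c\setminus\{0\}$. Rescaling shows that this term is the
pull-back by $\Phi$ of a harmonic function on $\RR^n\setminus\{0\}$,
homogeneous of degree $j/d$. So it vanishes unless $d$ divides $j$.
Applied to $\Delta t^2-2c=-2t\tr S_\xi+O(t^2)$, whose leading term is
linear, this gives $\tr S_\xi=0$. Next,
\[
R^{2-n}-a^{2-n}t^{2-c}=(2-n)a^{2-n}t^{3-c}q_1+O(t^{4-c})
\]
has Laplacian $O(t^{2-c})$, because $\Delta_h|y|^{2-n}=O(|y|^{2-n})$ and
$\tr S_\xi=0$. So $t^{3-c}q_1$ is harmonic. By (\ref{eq:codim}),
$3-c\equiv1$ modulo $d$, and therefore $q_1=0$.

\emph{Step 3: the second-order terms.}
Since $h$ is smooth, $\Delta_h\log|y|=(n-2)|y|^{-2}+O(1)$. Also
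$\lambda=R\,|\nabla\log R|$. Hence
\[
\Delta\log R=(n-2)|\nabla\log R|^2+O(t^{2d-2}),\qquad
|\nabla\log R|^2=\frac{d^2}{t^2}+4dq_2+O(t).
\]
Let $\Delta_S$ be the Laplacian of the unit normal sphere at $x_0$. The
constant term of $\Delta\log R$ is $-d\beta+2cq_2+\Delta_Sq_2$. Comparing
constant terms and using (\ref{eq:codim}), we obtain
\begin{equation}
d\,\beta=\Delta_Sq_2-2(c-4)q_2 .
\label{eq:second}
\end{equation}
We also have
$\log\lambda=\mathrm{const}+(d-1)\log t+(1+2/d)\,t^2q_2+O(t^3)$. So the
Laplacian of $t$ for the metric $h_0$ is
\[
\Delta_0t=\Delta t-(n-2)\,\partial_t\log\lambda
=\frac{n-1}{t}-\beta_0t+O(t^2),
\]
where $\beta_0=\beta+2(n-2)(1+2/d)\,q_2$. By O'Neill's formula $h_0$ has
positive curvature, so $\partial_t\Delta_0t+(\Delta_0t)^2/(n-1)\le0$. This
gives $\beta_0\ge0$, that is,
\[
-2q_2\le\frac{d\,\beta}{(n-2)(d+2)} .
\]
Integrating (\ref{eq:second}) over the normal sphere, we find
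\[
\int\beta\le\frac{c-4}{(n-2)(d+2)}\int\beta .
\]
By (\ref{eq:codim}) the factor on the right is less than $1$. This
contradicts $\beta>0$.
\end{proof}

The smoothness of $h$ cannot be dispensed with here:

\begin{example}
(cf.\ \cite{Br}) Away from the poles, the suspension $S^4\to S^3$ of the
Hopf map is a harmonic morphism for the metric
$h=d\tau^2+\tau^2(1-\tau/2)^2g_{S^2}$, where $\tau=1-\cos t$ and $t$ is the
distance from a pole. Its dilation $\sin t$ is basic and tends to zero at
the poles. At their images $h$ is only Lipschitz.
\end{example}

We can now prove the main result.

\begin{theorem}\label{th:main}
Let $\phi:S^m\to(N^n,h)$ be a non-constant harmonic morphism from the
round sphere to a connected smooth Riemannian manifold of dimension
$n\ge3$. Then, after $h$ is multiplied by a constant,
\[
\phi=\nu\circ\pi\circ A,
\]
where $A\in O(m+1)$, $\pi$ is the identity of $S^m$ or one of the Hopf
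fibrations {\rm(\ref{eq:hopf})}, and $\nu$ is a Riemannian covering.
Conversely, every such map is a harmonic morphism.
\end{theorem}

\begin{proof}
We have $m\ge n$. If $m=n$, then $\phi$ is a local homothety \cite{Fu},
and so a covering. Let $m>n$. By Proposition \ref{pr:crit}, $\phi$ is a
fibre bundle, so its lift to the universal cover $\tilde N$ has connected
fibres. By Proposition \ref{pr:basic}, $\lambda$ descends to $\tilde N$,
and the lift is a Riemannian submersion onto $(\tilde N,\lambda^{-2}h)$.

A Riemannian submersion from a round sphere with connected fibres, and
with base and fibres of positive dimension, is metrically congruent to a
Hopf fibration \cite{GG,Wi}. In particular the fibres of $\phi$ are totally
geodesic. By (\ref{eq:fol}) the horizontal derivatives of $\lambda$ vanish,
so $\lambda$ is constant. This gives the stated form. The converse holds
because Riemannian submersions with minimal fibres are harmonic morphisms.
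\end{proof}

\begin{corollary}
Let $m>n\ge3$.

{\rm(a)} If $m$ is even or $m\ge2n$, every harmonic morphism from $S^m$ to
a Riemannian $n$-manifold is constant.

{\rm(b)} If $h$ is any smooth metric on $S^n$ and $\phi:S^m\to(S^n,h)$ is a
non-constant harmonic morphism, then $h$ has constant curvature and $\phi$
is congruent, up to scale, to the Hopf map $S^7\to S^4$ or
$S^{15}\to S^8$.

{\rm(c)} A non-constant harmonic morphism from a spherical space form,
$\CC P^k$ or $\HH P^k$ to a Riemannian $n$-manifold has constant dilation
and totally geodesic fibres.
\end{corollary}

\begin{proof}
Parts (a) and (b) are read off from (\ref{eq:hopf}). For (c), compose with
the covering or the Hopf fibration from a sphere, and apply Theorem
\ref{th:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABB} R. Ababou, P. Baird and J. Brossard, Polyn\^omes
semi-conformes et morphismes harmoniques, \emph{Math. Z.} 231 (1999),
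589--604.

\bibitem{An} A. Andreotti, Th\'eor\`emes de d\'ependance alg\'ebrique sur
les espaces complexes pseudo-concaves, \emph{Bull. Soc. Math. France} 91
(1963), 1--38.

\bibitem{BW1} P. Baird and J. C. Wood, Bernstein theorems for harmonic
morphisms from $\RR^3$ and $S^3$, \emph{Math. Ann.} 280 (1988), 579--603.

\bibitem{BW2} P. Baird and J. C. Wood, Weierstrass representations for
harmonic morphisms on Euclidean spaces and spheres, arXiv:dg-ga/9512010.

\bibitem{BW3} P. Baird and J. C. Wood, \emph{Harmonic morphisms between
Riemannian manifolds}, London Math. Soc. Monographs 29, Oxford University
Press, 2003.

\bibitem{Br} R. L. Bryant, Harmonic morphisms with fibers of dimension
one, \emph{Comm. Anal. Geom.} 8 (2000), 219--265.

\bibitem{DF} H. Donnelly and C. Fefferman, Nodal sets of eigenfunctions on
Riemannian manifolds, \emph{Invent. Math.} 93 (1988), 161--183.

\bibitem{EH} P. M. Eakin and G. A. Harris, When $\Phi(f)$ convergent
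implies $f$ is convergent, \emph{Math. Ann.} 229 (1977), 201--210.

\bibitem{EY} J. Eells and P. Yiu, Polynomial harmonic morphisms between
Euclidean spheres, \emph{Proc. Amer. Math. Soc.} 123 (1995), 2921--2925.

\bibitem{Fu} B. Fuglede, Harmonic morphisms between Riemannian manifolds,
\emph{Ann. Inst. Fourier} 28 (1978), 107--144.

\bibitem{GZ} C. R. Graham and M. Zworski, Scattering matrix in conformal
geometry, \emph{Invent. Math.} 152 (2003), 89--118.

\bibitem{GG} D. Gromoll and K. Grove, The low-dimensional metric
foliations of Euclidean spheres, \emph{J. Differential Geom.} 28 (1988),
143--156.

\bibitem{Is} T. Ishihara, A mapping of Riemannian manifolds which
preserves harmonic functions, \emph{J. Math. Kyoto Univ.} 19 (1979),
215--229.

\bibitem{LR} A. Lytchak and M. Radeschi, Algebraic nature of singular
Riemannian foliations in spheres, arXiv:1504.04039.

\bibitem{PW} R. Pantilie and J. C. Wood, Harmonic morphisms with
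one-dimensional fibres on Einstein manifolds, arXiv:math/0106101.

\bibitem{Ri} O. Riedler, Polynomial harmonic morphisms and eigenfamilies
on spheres, arXiv:2310.19565.

\bibitem{Wi} B. Wilking, Index parity of closed geodesics and rigidity of
Hopf fibrations, \emph{Invent. Math.} 144 (2001), 281--295.

\bibitem{Ze} M. Zerner, Domaines d'holomorphie des fonctions v\'erifiant
une \'equation aux d\'eriv\'ees partielles, \emph{C. R. Acad. Sci. Paris}
272 (1971), 1646--1648.

\end{thebibliography}

\end{document}
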